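\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
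\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}

\title{Cohen--Macaulay stable limits in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\textsc{Abstract.} We consider a smooth canonically polarized variety of
dimension $n$ over a $p$-adic field of absolute ramification index $e$, with
$en<p-1$. Suppose that it has a semi-stable model whose logarithmic special
fiber lifts modulo $p^2$. We prove that its log canonical limit, whenever it
exists, is Cohen--Macaulay, satisfies Kodaira vanishing and has a semi-log
canonical special fiber. Reduced boundaries are allowed, and we deduce that
gluing commutes with specialization for normal crossing generic fibers. There is
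no restriction on the dimension or the volume. The proof uses integral $p$-adic
Hodge theory to carry the Deligne--Illusie splitting across flips.

\bigskip
\noindent
\emph{Keywords and MS classification: Stable varieties, semi-log canonical
singularities, vanishing theorems, mixed characteristic. 14B05, 14E30, 14F17,
14G45, 14J10.}
\end{quote}

\tableofcontents

\section{Introduction}

The compact moduli theory of canonically polarized varieties rests on a recipe
for one-parameter limits: choose a semi-stable model, and pass to its log
canonical model. For the outcome to be a family of stable varieties, its special
fiber must be $S_2$, and its pluricanonical sheaves must commute with base
change. In characteristic zero both facts come from the Kawamata--Viehweg
vanishing theorem; see \cite{Kol13,Kol23}.

In positive and mixed characteristic this part of the theory is understood
mainly for families of surfaces. In residue characteristic $p>5$, Arvidsson,
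Bernasconi and Patakfalvi proved the $S_2$ property for normal total spaces
\cite{ABP}. Posva showed that gluing commutes with passing to the special fiber,
which gives the demi-normal case \cite[Theorems 3--5]{Pos21}. These arguments use
vanishing theorems specific to threefolds \cite{BK}, and Posva points out at the
end of \cite[\S 4.1]{Pos21} that their ingredients are not known in higher
dimensions.

Some hypothesis is certainly needed. In equicharacteristic $p$, Koll\'ar found
degenerations of stable threefold pairs with non-$S_2$ special fiber for every
$p$ \cite{Kol22}. In larger dimensions this happens even when the general fiber
is smooth \cite{Kol22,Pos25}. On the positive side, vanishing for threefolds of
Fano type in large characteristic is the subject of recent work of Jiang
\cite{Jia}. We are not aware of a positive result in arbitrary dimension that
assumes nothing more about the singularities of the limit, or about a resolution
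of it.

In this paper we prove such a result. Let $R$ be a complete DVR of mixed
characteristic $(0,p)$, with uniformizer $\pi$, fraction field $K$,
algebraically closed residue field $k$ and absolute ramification index $e$. Let
$(V,B)$ be a projective simple normal crossing (snc) pair over $K$, with $B$
reduced and possibly empty. An \emph{lc limit} of $(V,B)$ is a normal scheme $Y$,
flat and projective over $R$ with generic fiber $V$, together with the closure
$D$ of $B$, such that $(Y,D+Y_\pi)$ is lc and $K_Y+D$ is ample. We call a
semi-stable model \emph{liftable} if its logarithmic special fiber lifts to
$W_2(k)$ (Definition~\ref{def:liftable}). For instance, every smooth model over
$W(k)$ is liftable, and so is every specialization of a semi-stable family over
$W(k)[[u]]$.

\begin{thmintro}[see Theorem~\ref{thm:vanishing} and
Proposition~\ref{prop:slc}]\label{intro:main}
Let $(V,B)$ be an snc pair of dimension $n$ over $K$ with a liftable semi-stable
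model, and assume that $en<p-1$. Let $(Y,D)$ be an lc limit of $(V,B)$. Then:
\begin{enumerate}
\item $\sO_Y(M)$ and $\sO_Y(M-D)$ are Cohen--Macaulay for every $\bQ$-Cartier
Weil divisor $M$. In particular $Y$ and $D$ are Cohen--Macaulay.
\item $H^i(Y,\sO_Y(K_Y+D+A))=0$ for every $i>0$ and every ample $\bQ$-Cartier
Weil divisor $A$.
\item $(Y_\pi,D_\pi)$ is slc, and
$\omega_Y^{[m]}(mD)|_{Y_\pi}\cong\omega_{Y_\pi}^{[m]}(mD_\pi)$ for every
$m\in\bZ$.
\end{enumerate}
\end{thmintro}

Thus $(Y,D)$ is a stable family in the strongest sense used in moduli theory.
Over $W(k)$ the numerical condition reads $p>n+1$, whatever the volume.

The proof of (a) and (b) only uses that $Y$ is obtained from the semi-stable
model by a birational contraction that does not increase the log canonical
divisor. So it applies along the Minimal Model Program (MMP) as well.

\begin{thmintro}[see Theorem~\ref{thm:vanishing}]\label{intro:mmp}
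Let $(\sX,\sB)$ be a liftable semi-stable pair of relative dimension $n$ over
$R$, with $en<p-1$ and with $K_\sX+\sB$ nef on the generic fiber. Then parts
\textup{(a)} and \textup{(b)} of Theorem~\ref{intro:main} hold for every pair
$(Y,D)$ obtained by finitely many steps of a $(K_\sX+\sB)$-MMP over $R$.
\end{thmintro}

The liftability hypothesis is the one of Deligne and Illusie \cite{DI}, in the
logarithmic form due to Kato \cite{Kat}. Their method, as developed by Hara
\cite{Har}, controls a singular variety through a liftable resolution. This is
not available here. The map $\sX\dashrightarrow Y$ involves flips, and to resolve
it one blows up subvarieties of the special fiber that have no reason to lift.

Instead we work on the $p$-adic analytic generic fiber, which all models share.
The lifting of $\sX_\pi$ defines there a cohomology class of degree $n$, with
coefficients in the sheaf $\sO^+/\pi$ twisted by $-(K_\sX+\sB)$. Since
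$K_Y+D\leq K_\sX+\sB$, it maps to a class with coefficients twisted by
$-(K_Y+D)$. Cup product with that class, followed by Faltings' trace on $Y$,
shows that multiplication by an element of valuation $en/(p-1)$ on
$\sO_Y(M-D)/\pi$ factors through a complex of $p$-adic nearby cycles. These
complexes satisfy Kodaira vanishing in the sense of almost mathematics. As
$en/(p-1)$ is smaller than the valuation of $\pi$, genuine vanishing follows.

Several ingredients are borrowed. The torsor of liftings that defines our class
is a logarithmic and truncated form of a construction from the $p$-adic Simpson
correspondence \cite{Fal,AGT}. The trace map, and the finiteness and duality
theorems for nearby cycles, are taken from Zavyalov \cite{ZavA,ZavP}. Almost
vanishing theorems of Kodaira type are due to Bhatt and Lurie, see
\cite[\S 3]{Bha}. Deducing the Cohen--Macaulay property from a splitting in the
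derived category is in the spirit of Kov\'acs \cite{Kov}. The new point is that
the class moves in the same direction as the MMP.

\bigskip
In the last section we turn to lc centers and gluing. We obtain counterparts of
\cite[Theorems 3--5]{Pos21} in every dimension.

\begin{thmintro}[Proposition~\ref{prop:strata}]\label{intro:strata}
In the situation of Theorem~\ref{intro:main}, the closure in $Y$ of every
stratum of $(V,B)$ is normal and Cohen--Macaulay. Scheme-theoretic intersections
of unions of such closures, with each other and with $Y_\pi$, are reduced.
\end{thmintro}

\begin{thmintro}[Theorem~\ref{thm:gluing}]\label{intro:gluing}
Let $X$ be flat and projective over $R$, with $(X,X_\pi)$ slc and $K_X$ ample.
Assume that $X_K$ is an snc variety of dimension $n$, that $en<p-1$, and that
each component of $X_K$, with its double locus as boundary, has a liftable
semi-stable model. Then $X$ is Cohen--Macaulay and $X_\pi$ is slc. Moreover
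$X_\pi$ is the quotient of the special fiber of the normalization of $X$ by the
gluing relation.
\end{thmintro}

We stress that we do not prove the existence of lc limits, which amounts to the
finite generation of the log canonical ring of $(\sX,\sB)$. In particular we do
not obtain properness of a moduli space. See Remark~\ref{rmk:limits} for what
remains.

\section{Preliminaries}

\subsection{Conventions and notations}\label{sec:conventions}
We keep $R,\pi,K,k,e$ as in the introduction. Let $C$ be the completion of an
algebraic closure of $K$, with ring of integers $\sO_C$ and maximal ideal $\fm$.
The valuation $v$ of $C$ is normalized by $v(\pi)=1$, so that $v(p)=e$. For
$\varepsilon\in\bQ_{>0}$, the symbol $p^\varepsilon$ denotes an element of
valuation $e\varepsilon$. We fix a compatible system of $p$-power roots of unity
to trivialize Tate twists, and let $\zeta$ be its term of order $p$. A module or
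a sheaf is \emph{almost zero} if $\fm$ kills it.

For singularities of pairs we follow \cite{Kol13} and \cite[\S 2]{Pos21}.
Canonical divisors are relative to $R$. On birational models they are defined by
one and the same rational form.

An \emph{snc pair} $(V,B)$ over $K$ consists of a smooth irreducible projective
variety and a reduced divisor whose components are smooth and meet
transversally. Its \emph{strata} are $V$ and the irreducible components of the
intersections of components of $B$. For a stratum $S$, we write $B_S$ for the
union of the strata strictly contained in $S$. Then $(S,B_S)$ is an snc pair.

Let $Y$ be normal and flat over $R$, and let $D$ be a reduced divisor such that
$(Y,D+Y_\pi)$ is lc. We use the following consequences of
\cite[2.31, 2.32]{Kol13}. The fiber $Y_\pi$ is reduced. At a codimension one
point it is regular or nodal, and in the nodal case the pair is not plt. At the
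generic points of $D\cap Y_\pi$, the schemes $Y$, $D$ and $Y_\pi$ are regular and
the two divisors are transversal.

\subsection{Semi-stable pairs and their models}

\begin{definition}\label{def:liftable}
A \textbf{semi-stable model} of an $n$-dimensional snc pair $(V,B)$ is a pair
$(\sX,\sB)$, flat and projective over $R$ with generic fiber $(V,B)$, such that
every closed point has a Zariski neighbourhood \'etale over
\[
\Spec R[t_0,\dots,t_n]/(t_0\cdots t_r-\pi),
\qquad\text{with }\sB=(t_{r+1}\cdots t_s=0).
\]
After a translation we may assume that $t_{s+1},\dots,t_n$ are units. We then
call $(t_0,\dots,t_n)$ a \textbf{chart}.

The divisor $\sX_\pi+\sB$ induces a log structure on $\sX_\pi$, which is log
smooth over the log point $(k,1\mapsto 0)$. The model is \textbf{liftable} if
this log scheme has a log smooth lifting $\widetilde{\sX}$ over
$(W_2(k),1\mapsto 0)$.
\end{definition}

On an affine open set, a log smooth lifting is unique up to isomorphism
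\cite[3.14]{Kat}. Over an affine chart, $\widetilde{\sX}$ is therefore \'etale
over $W_2(k)[t_0,\dots,t_n]/(t_0\cdots t_r)$, with the log structure generated by
$t_0,\dots,t_s$.

\begin{example}
If $R=W(k)$ and $\sX$ is smooth over $R$, its reduction modulo $p^2$ provides a
lifting. If $(\sX,\sB)$ is obtained by setting $u=\pi$ in a family over
$W(k)[[u]]$ with local equations $t_0\cdots t_r=u$, one gets a lifting by setting
$u=p^2=0$. A lifting also exists when the logarithmic tangent sheaf of $\sX_\pi$
has vanishing $H^2$ \cite[3.14]{Kat}.
\end{example}

\begin{definition}\label{def:nonpositive}
Let $(\sX,\sB)$ be a semi-stable model of $(V,B)$. Let $Y$ be normal, flat and
projective over $R$ with generic fiber $V$, and let $D$ be the closure of $B$. We
say that $(Y,D)$ is a \textbf{non-positive model} of $(\sX,\sB)$ if:
\begin{enumerate}
\item $Y\dashrightarrow\sX$ is a local isomorphism at the generic points of
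$Y_\pi$;
\item $K_Y+D$ is $\bQ$-Cartier and
\[
G:=f^*(K_\sX+\sB)-g^*(K_Y+D)\geq 0,
\]
where $f\colon W\to\sX$ and $g\colon W\to Y$ are the projections from the
normalized graph.
\end{enumerate}
\end{definition}

If $K_V+B$ is nef, the steps of a $(K_\sX+\sB)$-MMP over $R$ do not modify the
generic fiber, and by the negativity lemma they produce non-positive models. The
next two lemmas are standard.

\begin{lemma}\label{lem:limit}
An lc limit $(Y,D)$ of $(V,B)$ is a non-positive model of every semi-stable model
$(\sX,\sB)$.
\end{lemma}
\begin{proof}
The divisor $G$ is vertical. Since $f^*\sX_\pi=g^*Y_\pi$, its coefficient along a
prime divisor $E$ is
\begin{equation}\label{eqn:discrepancy}
a(E;Y,D+Y_\pi)-a(E;\sX,\sB+\sX_\pi).
\end{equation}
Both pairs are lc. So this number is non-negative if $E$ is a component of
$\sX_\pi$, and non-positive if $E$ is a component of $Y_\pi$. In particular
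$f_*G\geq0$. As $-G$ is $f$-nef, the negativity lemma \cite[\S 2]{BMP} gives
$G\geq 0$.

Now let $E\subset W$ be the strict transform of a component of $Y_\pi$. By the
above, $E$ is not a component of $G$. Suppose that $f$ contracts $E$. Through a
general point of $E$ there is then a curve $Q$ contracted by $f$. It is neither
contracted by $g$ nor contained in the support of $G$. This gives
$0=g^*(K_Y+D)\cdot Q+G\cdot Q>0$, which is absurd.
\end{proof}

\begin{lemma}\label{lem:strata}
Let $S$ be a stratum of $(V,B)$.
\begin{enumerate}
\item If $(V,B)$ has a liftable semi-stable model, then so does $(S,B_S)$.
\item Let $(Y,D)$ be an lc limit of $(V,B)$. Let $Y_S$ be the normalization of
the closure of $S$ in $Y$, and $D_S\subset Y_S$ the closure of $B_S$. Then
$(Y_S,D_S)$ is an lc limit of $(S,B_S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By induction we may assume that $S$ is a component of $B$.

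The closure of $S$ in $\sX$ is given in charts by one equation $t_j=0$ with
$r<j\leq s$, so it is semi-stable. On $\widetilde{\sX}$, each generator $t_i$ of
the log structure is well defined up to a unit. Hence the subschemes $(t_j=0)$,
with the log structures generated by the remaining $t_i$, glue to a lifting. This
proves (a).

Let $\bar S$ be the closure of $S$ in $Y$, and put
$\Theta=\Diff_{Y_S}(D-\bar S)$. By adjunction \cite[4.2, 4.5, 4.8]{Kol13}, the
divisor $\Theta$ is effective, $K_{Y_S}+\Theta$ is ample, and
$(Y_S,\Theta+Y_{S,\pi})$ is lc. The last property forbids vertical components in
$\Theta$. On the generic fiber $\Theta$ equals $B_S$, so $\Theta=D_S$.
\end{proof}

\subsection{Nearby cycles}\label{sec:nearby}
Let $Z$ be a flat projective $\sO_C$-scheme whose generic fiber is smooth of pure
dimension $d$. We write $Z^\an$ for the adic space of the generic fiber,
$Z_0=Z\otimes\sO_C/p$, and $\nu\colon Z^\an_{\text{\'et}}\to Z_0$ for the
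specialization morphism. For $U\subset Z_0$ open, $U^\an\subset Z^\an$ denotes
its preimage. Cohomology of torsion sheaves is \'etale. Cohomology of completed
sheaves such as $\widehat{\sO}^+$ is pro-\'etale, and the two agree modulo powers
of $p$ \cite{Sch13}. The stalk of $\sO^+/p$ at a geometric point is $L^+/p$, where
$L^+$ is the valuation ring of the algebraically closed residue field of that
point.

We use three results from the literature.

\smallskip
\noindent\textbf{(N1)} \cite[Theorem 6.13.5 and \S 1.2]{ZavA} The cohomology
sheaves of $\sP:=R\nu_*(\sO^+/p)$ are quasi-coherent and almost coherent, and they
are almost zero outside the degrees $[0,d]$. For every $\varepsilon>0$, an almost
coherent sheaf on $Z_0$ receives a map from a finitely presented sheaf with kernel
and cokernel killed by $p^\varepsilon$.

\smallskip
\noindent\textbf{(N2)} \cite[see \S 1.2, steps (5) and (6)]{ZavP} If the special
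fiber of $Z$ is reduced, then $\sP$ is almost isomorphic to
$R\mathcal{H}om(\sP,\omega^\bullet_{Z_0})[-2d]$. By almost Grothendieck duality
\cite[Theorem 5.5.5]{ZavA} we get, for each line bundle $H$ on $Z$, an almost
isomorphism
\[
R\Gamma(Z_0,\sP\otimes H^{-1})\simeq
R\mathrm{Hom}_{\sO_C/p}\big(R\Gamma(Z_0,\sP\otimes H),\sO_C/p\big)[-2d].
\]

\smallskip
\noindent\textbf{(N3)} \cite[3.23, 3.24]{SchS} For a line bundle $\mathcal{N}$ on
$Z^\an$ and an open set $T\subset Z^\an$, there is an $\sO(T)$-linear Hodge--Tate
map
\[
\HT\colon H^d(T,\widehat{\sO}\otimes\mathcal{N})\longrightarrow
H^0(T,\Omega^d\otimes\mathcal{N}),
\]
natural in $T$ and $\mathcal{N}$. For units $t_1,\dots,t_d$ on $T$, write
$\kappa(t)$ for the cup product of their Kummer classes, with coefficients in
$\bZ_p$ or $\bZ/p$. Write $\dlog t=\dlog t_1\wedge\dots\wedge\dlog t_d$. With a
suitable choice of sign, $\HT(\kappa(t))=\dlog t$.

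Suppose that $U\subset Z_0$ is affine, that $A$ is the ring of the corresponding
formal open subscheme, and that $t_1,\dots,t_d\in A^\times$ are \'etale
coordinates. Then $H^d(U^\an,\widehat{\sO}^+)$ is almost the direct sum of
$A\cdot\kappa(t)$ and a torsion module \cite[5.5, 5.6]{Sch13},
\cite[\S 8]{BMS}. An element $h\in A[1/p]$ with $\fm h\subset A$ belongs to $A$.
Therefore
\begin{equation}\label{eqn:HTintegral}
\HT\big(H^d(U^\an,\widehat{\sO}^+)\big)=A\cdot\dlog t.
\end{equation}

\smallskip
We need to twist by divisors that are only $\bQ$-Cartier. Let $\sL$ be an
invertible $\sO^+$-module on $Z^\an_{\text{\'et}}$. We say that $\sL$ is
\emph{$\bQ$-Cartier on $Z$} if some positive power $\sL^{m}$ is the pullback of a
line bundle $H$ on $Z$. We say that it is \emph{ample on $Z$} if moreover $H$ can
be chosen ample. The next statement is a variant of the almost vanishing theorems
of \cite[\S 3]{Bha}.

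\begin{proposition}\label{prop:almost}
Let $\sL$ be $\bQ$-Cartier on $Z$, and put
$\widehat{\sL}=\sL\otimes\widehat{\sO}^+$.
\begin{enumerate}
\item Let $U\subset Z_0$ be affine. Then $H^i(U^\an,\sL/\pi)$ is almost zero for
$i>d$, and $H^d(U^\an,\widehat{\sL})/\pi\to H^d(U^\an,\sL/\pi)$ is an almost
isomorphism.
\item If $\sL^{-1}$ is ample on $Z$, then $H^i(Z^\an,\sL/\pi)$ is almost zero for
$i<d$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first prove the two vanishing statements for $\sL/p$ in place of $\sL/\pi$.

\emph{Step 1: Frobenius.} Let $q$ be a power of $p$. On stalks one sees that
$s\mapsto s^q$ is an isomorphism $\sL/p^{1/q}\to\sL^q/p$, semilinear for the
$q$-th power map. Moreover $\sL/p$ has a filtration with $q$ graded pieces, each
isomorphic to $\sL/p^{1/q}$. So for every open set $T$:
\begin{equation}\label{eqn:frobenius}
p^\varepsilon H^i(T,\sL^q/p)=0\ \Longrightarrow\
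p^{\varepsilon/q}H^i(T,\sL/p^{1/q})=0\ \Longrightarrow\
p^\varepsilon H^i(T,\sL/p)=0.
\end{equation}
In particular we may replace $\sL$ by $\sL^q$, and assume that the index $m$ is
prime to $p$.

\emph{Step 2: reduction to $m=1$.} Write $H$ as a difference of two very ample
line bundles. For each of them, pull back the $m$-th power map of projective
space along the corresponding morphism, placed in general position. This is the
Bloch--Gieseker construction. By Kleiman's transversality theorem the generic
fiber stays smooth, and $H$ acquires an $m$-th root $H'$. The $m$-th power of
$\sL\otimes H'^{-1}$ is now trivial, so this sheaf is trivialized by a
$\mu_m$-torsor over the generic fiber. We normalize in that torsor. By the reduced
fiber theorem \cite{BLR}, the normalization is finite and has reduced special
fiber.

On generic fibers, each of these three covers is the quotient by a finite group
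of order prime to $p$. By averaging, $\sL/p$ is a direct summand of the
pushforward of its pullback. Finite maps preserve affineness and ampleness. So we
may assume that $\sL$ is the pullback of a line bundle on $Z$, and that $Z$ has
reduced special fiber.

\emph{Step 3: the case $m=1$.} The almost vanishing of $H^i(U^\an,\sL/p)$ for
$i>d$ is now (N1). For (b), let $\sL^{-1}$ be the pullback of the ample line
bundle $H$, and fix $\varepsilon>0$. Approximate the cohomology sheaves of $\sP$
by finitely presented ones, and apply Serre vanishing to those. Only boundedly
many degrees are involved. So for $q\gg0$, multiplication by $p^\varepsilon$ is
almost zero on $\tau_{>d}R\Gamma(Z_0,\sP\otimes H^q)$. In (N2), the truncation
$\tau_{\leq d}$ contributes only to degrees $\geq d$. Hence $p^{2\varepsilon}$
kills $H^i(Z^\an,\sL^q/p)$ for $i<d$. By \eqref{eqn:frobenius} it kills
$H^i(Z^\an,\sL/p)$, and $\varepsilon$ was arbitrary.

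\emph{Step 4: from $p$ to $\pi$.} In (a), d\'evissage shows that
$H^i(U^\an,\sL/p^j)$ is almost zero for all $i>d$ and $j\geq1$. So the transition
maps in degree $d$ are almost surjective. By the Milnor sequence,
$H^i(U^\an,\widehat{\sL})$ is almost zero for $i>d$. Both claims of (a) now follow
from the sequence $0\to\widehat{\sL}\to\widehat{\sL}\to\sL/\pi\to0$.

In (b) we use induction on $i<d$. If $H^{i-1}(\sL/\pi)$ is almost zero, then so is
$H^{i-1}(\sL/\pi^{e-1})$. Thus $H^i(\sL/\pi)\to H^i(\sL/p)$ is almost injective,
and we are done.
\end{proof}

\section{Vanishing on non-positive models}

This section proves Theorem~\ref{intro:mmp} and the first two parts of
Theorem~\ref{intro:main}.

\begin{notation}\label{not:main}
We fix the following data.
\begin{itemize}
\item $(V,B)$ is an snc pair of dimension $n\geq1$ over $K$, and $en<p-1$.
\item $(\sX,\sB)$ is a semi-stable model with a lifting $\widetilde{\sX}$.
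\item $(Y,D)$ is a non-positive model of $(\sX,\sB)$.
\item $V^\an$ is the adic space of $V_C$, and $j\colon V^\circ\to V^\an$ is the
complement of $B$.
\item $\sA=\sO^+/\pi$ on $V^\an_{\text{\'et}}$, and
$\nu\colon V^\an_{\text{\'et}}\to Y_\pi$ is the specialization morphism of $Y$.
\item For a coherent sheaf $\sF$ on $Y$, we put
$\overline{\sF}=(\sF/\pi)\otimes_k\sO_C/\pi$.
\end{itemize}
\end{notation}

Let $M$ be a $\bQ$-Cartier Weil divisor on a normal projective model of $V$. We
define $\sO^+(M)\subset\sO_{V^\an}(M|_V)$ as follows. Over an open set of the
model on which $mM=\mathrm{div}(h)$ with $m>0$, it consists of the sections $s$
with $|s^mh|\leq1$. Units have $m$-th roots \'etale locally, so $\sO^+(M)$ is an
invertible $\sO^+$-module. It is $\bQ$-Cartier in the sense of
\S\ref{sec:nearby}, and multiplicative in $M$. We put $\sA(M)=\sO^+(M)/\pi$.

The inequality $G\geq0$ of Definition~\ref{def:nonpositive} gives an inclusion
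\begin{equation}\label{eqn:inclusion}
\sO^+(-K_\sX-\sB)\subseteq\sO^+(-K_Y-D)
\end{equation}
of subsheaves of $\sO_{V^\an}(-K_V-B)$. It is an equality over every open set on
which $\sX$ and $Y$ agree.

\subsection{The class of a lifting}
The sheaf $\sA$ has a lifting modulo $p^2$ of its own. Choose $\varpi\in\sO_C$
with $\varpi^p=\pi$, and set
\[
\widetilde{\sA}=W_2(\sA)/([\varpi]),\qquad
\theta\colon\widetilde{\sA}\to\sA,\quad\theta(a_0,a_1)=a_0^p.
\]
We make $\widetilde{\sA}$ a $W_2(k)$-algebra through the inverse of the Frobenius
of $k$. Then $\theta$ is $W_2(k)$-linear.

\begin{lemma}\label{lem:witt}
The map $\theta$ is surjective and its kernel has square zero. The map
$b\mapsto(0,b)$ is an isomorphism of $\sA$-modules $\sA\to\ker\theta$. In
$\widetilde{\sA}$ we have $[\zeta]=1+(0,c)$, where $c\in\sO_C$ has valuation
$e/(p-1)$.
\end{lemma}
\begin{proof}
On stalks, the Frobenius of $\sA$ is surjective with kernel $\varpi\sA$. In
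$W_2(\sA)$ we have
\[
[\varpi]\cdot(a_0,a_1)=(\varpi a_0,0),\qquad(a_0,a_1)\cdot(0,b)=(0,a_0^pb).
\]
The first two assertions follow.

In $W_2(\sO_C)$, the ghost components of $[\zeta]-1$ are $\zeta-1$ and $0$. Hence
$[\zeta]-1=[\zeta-1]+(0,c)$ with $c=-(\zeta-1)^p/p$. Since $v(\zeta-1)=e/(p-1)$
exceeds $v(\varpi)=1/p$, the term $[\zeta-1]$ vanishes in $\widetilde{\sA}$.
Finally $v(c)=ep/(p-1)-e=e/(p-1)$.
\end{proof}

\begin{proposition}\label{prop:class}
There exist $a\in\sO_C$ with $v(a)=en/(p-1)$ and a class
$\Gamma\in H^n(V^\circ,\sA(-K_\sX-\sB))$ such that, over every affine chart
$(t_0,\dots,t_n)$ of $\sX$,
\[
\Gamma=a\cdot\kappa(t)\otimes(\dlog t)^{-1},\qquad t=(t_1,\dots,t_n).
\]
\end{proposition}
\begin{proof}
We work on the \'etale site of $V^\circ$, where the functions of any chart are
invertible in $\sO$. Let $\sM=\sO^+\cap\sO^\times$. Give $\sA$ the log structure
associated with the natural map $\sM\to\sA$, and give $\widetilde{\sA}$ the log
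structure associated with $m\mapsto[m]$. Both are integral, with characteristic
monoid $\sM/(\sO^+)^\times$.

The map $\theta$, together with $m\mapsto m^p$ on $\sM$, is a morphism of log
rings. Value groups of algebraically closed fields are uniquely divisible, so this
morphism is bijective on characteristic monoids. It is therefore a strict
square-zero thickening. It lies over $(W_2(k),1\mapsto0)\to(k,1\mapsto0)$, where
$1$ is sent to $\varpi$ upstairs and to $\pi$ downstairs.

Specialization to $\sX$ gives a morphism of log rings from the inverse image of
$\sO_{\sX_\pi}$ to $\sA$. Let $\mathcal{T}$ be the sheaf of its liftings to
morphisms of log rings, over $(W_2(k),1\mapsto0)$, from the inverse image of
$\sO_{\widetilde{\sX}}$ to $\widetilde{\sA}$. Two liftings differ by a unique log
derivation with values in $\ker\theta=\sA$, and every log derivation occurs
\cite[3.9]{Kat}. So $\mathcal{T}$ is a pseudo-torsor under $T\otimes\sA$, where
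$T$ is the logarithmic tangent sheaf of $\sX_\pi$. In a chart, $T$ has the basis
$\partial_1,\dots,\partial_n$ dual to $\dlog t_1,\dots,\dlog t_n$.

Over an affine chart we can write down sections of $\mathcal{T}$. \'Etale locally,
choose $p$-th roots $\tau_i$ of $t_i$ for $1\leq i\leq n$, and put
$\tau_0=\varpi/(\tau_1\cdots\tau_r)$. Then $\theta[\tau_i]=t_i$ and
$[\tau_0]\cdots[\tau_r]=0$. So $t_i\mapsto[\tau_i]$ defines a ring map
\[
W_2(k)[t_0,\dots,t_n]/(t_0\cdots t_r)\longrightarrow\widetilde{\sA}.
\]
By \'etaleness it extends uniquely to a lifting on $\sO_{\widetilde{\sX}}$. On log
structures we send $t_i$ to $\tau_i$. Thus $\mathcal{T}$ is a torsor; let
$\gamma\in H^1(V^\circ,T\otimes\sA)$ be its class.

Replace $\tau_i$ by $\zeta^{b_i}\tau_i$ for $1\leq i\leq n$. By
Lemma~\ref{lem:witt}, the lifting changes by the derivation
$c\sum_ib_i\partial_i$. Hence over the chart
\[
\gamma=c\sum_{i=1}^n\kappa(t_i)\otimes\partial_i,
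\]
where $\kappa(t_i)$ is the Kummer class of $t_i$ with $\bZ/p$ coefficients. Let
$\Gamma$ be the image of $\gamma^{\cup n}$ under the map from $T^{\otimes n}$ to
$\bigwedge^nT=\sO_\sX(-K_\sX-\sB)/\pi$. It has the stated form with
$a=\pm n!\,c^n$, where the sign does not depend on the chart. Since $n<p$, we have
$v(a)=en/(p-1)$.
\end{proof}

\subsection{The trace map}
We call an affine open set $U\subset Y_\pi$ \emph{small} if it is the special
fiber of an open subset common to $\sX$ and $Y$ that carries a chart with
$r=s=0$. Thus $Y$ is smooth over $R$ along $U$, the divisor $D$ does not meet $U$,
and $t_1,\dots,t_n$ are invertible \'etale coordinates. By
Definition~\ref{def:nonpositive}(a), each generic point of $Y_\pi$ has a basis of
small neighbourhoods.

The next construction is a twisted form of the integral Faltings trace of
\cite{ZavP}.

\begin{proposition}\label{prop:trace}
Let $N$ be a $\bQ$-Cartier Weil divisor on $Y$, and put $\sG=\sO_Y(K_Y+N)$. In the
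derived category of sheaves of almost $\sO_C$-modules on $Y_\pi$, there is a
morphism
\[
\tr\colon R\nu_*\sA(N)[n]\longrightarrow\overline{\sG}
\]
with the following property. On a small open set it sends $s\cdot\kappa(t)$ to
$s\cdot\dlog t$, for every local section $s$ of $\sO_Y(N)$.
\end{proposition}
\begin{proof}
Let $\sL=\sO^+(N)$. By Proposition~\ref{prop:almost}(a), the complex
$R\nu_*\sA(N)$ is almost concentrated in degrees $\leq n$. Its cohomology sheaf in
degree $n$ is almost the sheaf associated with
$U\mapsto H^n(U^\an,\widehat{\sL})/\pi$, for $U$ affine. It suffices to map this
presheaf to $\overline{\sG}$.

Let $\widehat{\sG}$ be the $p$-adic completion of $\sG\otimes_R\sO_C$. It has no
$\pi$-torsion. For $U$ affine we have $\widehat{\sG}(U)/\pi=\overline{\sG}(U)$, and
(N3) provides a map
\[
\HT\colon H^n(U^\an,\widehat{\sL})\longrightarrow
H^0(U^\an,\Omega^n(N|_V))=\widehat{\sG}(U)[1/\pi].
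\]
We claim that it lands in $\widehat{\sG}(U)$.

Choose small open sets $U_1,\dots,U_l\subset U$ along which $N$ is principal, and
whose union contains all generic points of $U$. Since $\sG$ is $S_2$, the sheaf
$\sG/\pi$ has no embedded points. So
$\overline{\sG}(U)\to\prod_\alpha\overline{\sG}(U_\alpha)$ is injective. It follows
that an element of $\widehat{\sG}(U)[1/\pi]$ lies in $\widehat{\sG}(U)$ as soon as
its restrictions lie in the modules $\widehat{\sG}(U_\alpha)$. By
\eqref{eqn:HTintegral}, this holds for the image of $\HT$, and the claim is proved.

Reducing $\HT$ modulo $\pi$ defines $\tr$. The last assertion is the formula
$\HT(\kappa(t))=\dlog t$.
\end{proof}

\begin{remark}
It is essential that the target of $\tr$ is $\overline{\sG}$ and not its
$S_2$-hull. We obtain this because classes of top degree almost lift to
characteristic zero, where the normality of $Y$ can be used.
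\end{remark}

\subsection{Proof of the vanishing theorem}

\begin{proposition}\label{prop:negative}
Let $M$ be a $\bQ$-Cartier Weil divisor on $Y$ with $-M$ ample, and put
$\sF=\sO_Y(M-D)$. Then $H^i(Y_\pi,\sF/\pi)=0$ for $i<n$.
\end{proposition}
\begin{proof}
Write $j_!\sA(M)$ for the extension by zero of $\sA(M)|_{V^\circ}$.

\emph{Step 1: $H^i(V^\an,j_!\sA(M))$ is almost zero for $i<n$.} Let $B_I$ denote
the intersection of the components of $B$ indexed by $I$. The description of the
stalks in \S\ref{sec:nearby} shows that the inverse image of $\sA$ on $B_I^\an$ is
the sheaf $\sO^+/\pi$ of that space. So there is an exact sequence
\[
0\to j_!\sA(M)\to\sA(M)\to\bigoplus_{|I|=1}\sA(M)|_{B_I}\to
\bigoplus_{|I|=2}\sA(M)|_{B_I}\to\cdots.
\]
Apply Proposition~\ref{prop:almost}(b) to the closure of $B_I$ in $Y$, after base
change to $\sO_C$. The term indexed by $I$ has almost no cohomology in degrees
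below $n-|I|$. This proves the step.

\emph{Step 2: a factorization.} A local section of $\sF$ defines a section of
$\sO^+(M)$ that vanishes along $B$. Its image in $\sA(M)$ has zero stalk at the
points of $B$. This gives a map $\iota\colon\overline{\sF}\to\nu_*j_!\sA(M)$.

Put $N=M-K_Y-D$, so that $\sF=\sO_Y(K_Y+N)$. By \eqref{eqn:inclusion}, the class
$\Gamma$ of Proposition~\ref{prop:class} has an image in
$H^n(V^\circ,\sA(-K_Y-D))$. Cup product with it is a morphism
$\sA(M)\to\sA(N)[n]$ in the derived category of $V^\circ$. Apply the exact functor
$j_!$ and compose with $j_!\sA(N)\to\sA(N)$. We obtain an almost morphism
\[
\Psi\colon\ \overline{\sF}\xrightarrow{\ \iota\ }R\nu_*j_!\sA(M)
\xrightarrow{\ \Gamma\ }R\nu_*\sA(N)[n]\xrightarrow{\ \tr\ }\overline{\sF}.
\]
Its source and target are sheaves, so $\Psi$ is a morphism of almost sheaves. On a
small open set \eqref{eqn:inclusion} is an equality, and a section $s$ of $\sF$ is
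sent to
\[
\tr\big(a\cdot(s/\dlog t)\cdot\kappa(t)\big)=as.
\]
A section of $\overline{\sF}$ is determined by its stalks at the generic points of
$Y_\pi$. Hence $\Psi$ is multiplication by $a$ on all of $Y_\pi$.

\emph{Step 3: conclusion.} Let $i<n$. By the first two steps, $a\fm$ kills
\[
H^i(Y_\pi,\overline{\sF})=H^i(Y_\pi,\sF/\pi)\otimes_k\sO_C/\pi,
\]
which is a free $\sO_C/\pi$-module. But $v(a)=en/(p-1)<1$, so $a\fm$ is not
contained in $\pi\sO_C$. Therefore the module is zero.
\end{proof}

\begin{theorem}\label{thm:vanishing}
In the situation of Notation~\ref{not:main}:
\begin{enumerate}
\item $\sO_Y(M)$ and $\sO_Y(M-D)$ are Cohen--Macaulay for every $\bQ$-Cartier Weil
divisor $M$, and $D$ is Cohen--Macaulay.
\item If $A$ is an ample $\bQ$-Cartier Weil divisor, then
$R\Gamma(Y,\sO_Y(K_Y+D+A))$ is a free $R$-module placed in degree zero.
\end{enumerate}
\end{theorem}
\begin{proof}
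Put $\sF=\sO_Y(M-D)$, and let $H$ be an ample Cartier divisor. By
Proposition~\ref{prop:negative} applied to $M-lH$, we have
$H^i(Y_\pi,\sF(-lH)/\pi)=0$ for $i<n$ and $l\gg0$. Thus $\sF/\pi$ is
Cohen--Macaulay \cite[5.72]{KM}. All closed points of $Y$ lie in $Y_\pi$, so $\sF$
is Cohen--Macaulay. Consequently
\begin{equation}\label{eqn:dual}
R\mathcal{H}om(\sF,\omega^\bullet_{Y/R})=\sO_Y(K_Y+D-M)[n],
\end{equation}
and the sheaf on the right is Cohen--Macaulay too. Since $K_Y+D$ is $\bQ$-Cartier,
every $\bQ$-Cartier Weil divisor has the form $K_Y+D-M$. The sequence
$0\to\sO_Y(-D)\to\sO_Y\to\sO_D\to0$ then shows that $D$ is Cohen--Macaulay.

For (b), take $M=-A$. By Proposition~\ref{prop:negative}, the complex
$R\Gamma(Y,\sF)\otimes^L_Rk$ is concentrated in degree $n$. So $R\Gamma(Y,\sF)$ is
a free module placed in degree $n$. We conclude by \eqref{eqn:dual} and
Grothendieck duality.
\end{proof}

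This proves Theorem~\ref{intro:mmp}. Together with Lemma~\ref{lem:limit}, it also
proves parts (a) and (b) of Theorem~\ref{intro:main}; the case $n=0$ is trivial.

\section{Fibers of the limit}

\begin{notation}\label{not:limit}
Let $(V,B)$ be an snc pair of dimension $n$ with a liftable semi-stable model.
Assume that $en<p-1$, and let $(Y,D)$ be an lc limit. For a stratum $S$, the pair
$(Y_S,D_S)$ is defined as in Lemma~\ref{lem:strata}. By that lemma it satisfies
the same hypotheses as $(Y,D)$.
\end{notation}

\subsection{The normal case}

\begin{proposition}\label{prop:slc}
The pair $(Y_\pi,D_\pi)$ is slc, and
$\omega_Y^{[m]}(mD)|_{Y_\pi}\cong\omega_{Y_\pi}^{[m]}(mD_\pi)$ for every $m\in\bZ$.
For $m\geq2$ this sheaf has no higher cohomology, and
\[
h^0\big(Y_\pi,\omega_{Y_\pi}^{[m]}(mD_\pi)\big)=h^0\big(V,m(K_V+B)\big).
\]
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:vanishing}, the schemes $Y_\pi$ and $D_\pi$ are
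Cohen--Macaulay. By \S\ref{sec:conventions}, it follows that $Y_\pi$ is
demi-normal, and that $D_\pi$ is reduced with generic points in the regular locus
of $Y_\pi$.

At a codimension one point of $Y_\pi$, the scheme $Y$ is Gorenstein and $D$ is
Cartier. So adjunction gives the desired isomorphism outside a subset of
codimension two in $Y_\pi$. The sheaf $\omega_Y^{[m]}(mD)|_{Y_\pi}$ is
Cohen--Macaulay by Theorem~\ref{thm:vanishing}, so the isomorphism extends. In
particular $K_{Y_\pi}+D_\pi$ is $\bQ$-Cartier. The normalization of
$(Y_\pi,D_\pi)$ is lc by adjunction \cite[4.8]{Kol13}.

The last assertion is Theorem~\ref{thm:vanishing}(b) for $A=(m-1)(K_Y+D)$, combined
with base change.
\end{proof}

This completes the proof of Theorem~\ref{intro:main}. Here is a consequence for
smooth families, whose special fiber need not be minimal.

\begin{corollary}
Let $\sX$ be smooth and projective over $W(k)$, with connected fibers of dimension
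$n<p-1$. Assume that its generic fiber $V$ is canonically polarized and has an lc
limit $Y$. Then $h^0(\sX_\pi,mK_{\sX_\pi})=h^0(V,mK_V)$ for every $m\geq2$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:limit}, the fiber $Y_\pi$ is birational to $\sX_\pi$. By
\eqref{eqn:discrepancy}, the pair $(Y,Y_\pi)$ is plt. So $Y_\pi$ is regular in
codimension one, and hence normal. Pluricanonical forms on the smooth proper
variety $\sX_\pi$ are regular on the smooth locus of $Y_\pi$. Therefore
$h^0(\sX_\pi,mK_{\sX_\pi})\leq h^0(Y_\pi,\omega_{Y_\pi}^{[m]})=h^0(V,mK_V)$. The
opposite inequality is semicontinuity.
\end{proof}

\subsection{Closures of strata}
An inclusion of strata $S'\subset S$ induces a finite map $Y_{S'}\to Y_S$. The
questions below are local, so we fix an affine open subset of a scheme over which
$Y$ is finite, and consider functions on its preimages. Let $Z$ be a union of
strata. A \emph{compatible family on $Z$} consists of a function $h_S$ on $Y_S$ for
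each stratum $S\subset Z$, such that $h_S$ pulls back to $h_{S'}$ whenever
$S'\subset S$.

\begin{lemma}\label{lem:extension}
Every compatible family on $B_S$ is induced by a function on $Y_S$. Consequently
every compatible family on a union of strata is induced by a function on $Y$.
\end{lemma}
\begin{proof}
A compatible family on $B_S$ gives a function $h$ on the normalization of $D_S$. It
descends to $D_S$ on the generic fiber, because $B_S$ has simple normal crossings.
It descends at the generic points of $D_{S,\pi}$, because $D_S$ is regular there.
By Theorem~\ref{thm:vanishing} the scheme $D_S$ is $S_2$. So $h$ is a function on
$D_S$, and it lifts to $Y_S$.

Now let a family be given on $Z\neq V$. Choose a stratum $S$ that is minimal among
those not contained in $Z$. Then $B_S\subset Z$, so the family extends to
$Z\cup S$. After finitely many steps we reach $Z=V$.
\end{proof}

\begin{proposition}\label{prop:strata}
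The closure of every stratum is normal and Cohen--Macaulay. Let $Z$ and $Z'$ be
unions of strata, with reduced closures $\bar Z$ and $\bar Z'$ in $Y$. Then the
scheme $\bar Z\cap\bar Z'$ is the reduced closure of $Z\cap Z'$, and the scheme
$\bar Z\cap Y_\pi$ is reduced.
\end{proposition}
\begin{proof}
A function on $Y_S$ defines a compatible family on $S$. So $\sO_Y\to\sO_{Y_S}$ is
surjective by Lemma~\ref{lem:extension}. Thus the closure of $S$ equals $Y_S$,
which is normal, and Cohen--Macaulay by Theorem~\ref{thm:vanishing}.

Let $h$ be a function on $Y$ that vanishes on $Z\cap Z'$. The family equal to $h$ on
$Z$ and to $0$ on $Z'$ is compatible, so it comes from a function $h'$ on $Y$. Then
$h=(h-h')+h'$ lies in the sum of the ideals of $\bar Z$ and $\bar Z'$. This proves
the second assertion.

By Lemma~\ref{lem:extension}, the ring of functions on $\bar Z$ is the ring of
compatible families on $Z$. If every member of such a family is divisible by $\pi$,
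the quotients are again compatible, by flatness. Hence $\sO_{\bar Z}/\pi$ embeds in
$\prod_{S\subset Z}\sO_{Y_S}/\pi$, which is reduced.
\end{proof}

\subsection{Commutativity of fibers and gluing}
Let $X$ be as in Theorem~\ref{intro:gluing}, and let $V_1,\dots,V_l$ be the
components of $X_K$. Let $(\bar X,\bar D)$ be the normalization with its conductor,
and $\tau$ the gluing involution of the normalization $\bar D^\nu$ of $\bar D$.
Since $(\bar X,\bar D+\bar X_\pi)$ is lc, the divisor $\bar D$ has no vertical
component. So $(\bar X,\bar D)$ is a disjoint union of pairs $(Y_i,D_i)$ as in
Notation~\ref{not:limit}.

\begin{theorem}\label{thm:gluing}
The scheme $X$ is Cohen--Macaulay and $X_\pi$ is slc. The sheaf $\sO_{X_\pi}$
consists of the functions on $\bar X_\pi$ whose pullback to $(\bar D^\nu)_\pi$ is
$\tau$-invariant. In other words, $X_\pi$ is the quotient of $\bar X_\pi$
considered in \cite[\S 4.1]{Pos21}.
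\end{theorem}
\begin{proof}
For a non-empty set $I\subset\{1,\dots,l\}$, let $Y_I$ be the normalization of the
closure of $\bigcap_{i\in I}V_i$ in $X$. For $i\in I$, it is a disjoint union of
closures of strata in $Y_i$. So it is empty or Cohen--Macaulay of dimension
$n+2-|I|$. Form the \v{C}ech complex on $X$ with terms
\[
\sC^r=\bigoplus_{|I|=r+1}\sO_{Y_I}.
\]
The map $\sO_X\to\mathcal{H}^0(\sC^\bullet)$ is an isomorphism on the generic fiber
and at the generic points of $X_\pi$. As $X$ is $S_2$ and the target is
torsion-free, it is an isomorphism.

We claim that $\sC^\bullet$ has no higher cohomology. Let $F_m\sO_{Y_I}$ be the sheaf
of functions that vanish on $Y_J$ for all $J\supset I$ with $|J|>m$. This defines a
finite increasing filtration of $\sC^\bullet$ by subcomplexes. Restriction gives an
injection
\[
F_m\sO_{Y_I}/F_{m-1}\sO_{Y_I}\longrightarrow
\bigoplus_{J\supset I,\ |J|=m}F_m\sO_{Y_J}.
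\]
A section of the target, extended by zero on the deeper strata, is a compatible
family. So the injection is bijective by Lemma~\ref{lem:extension}. The $m$-th
graded piece of $\sC^\bullet$ is therefore the sum, over $|J|=m$, of the cochain
complexes of the simplex with vertex set $J$ and coefficients in $F_m\sO_{Y_J}$.
These have no higher cohomology, which proves the claim.

Thus $\sC^\bullet$ is a resolution of $\sO_X$. At a closed point $x$ we have
$H^i_x(\sC^r)=0$ for $i+r\leq n$. Hence $H^i_x(\sO_X)=0$ for $i\leq n$, and $X$ is
Cohen--Macaulay. All terms of the resolution are flat over $R$, so it stays exact
modulo $\pi$. In particular
\begin{equation}\label{eqn:equalizer}
0\to\sO_{X_\pi}\to\bigoplus_i\sO_{Y_{i,\pi}}\to
\bigoplus_{i<i'}\sO_{Y_{\{i,i'\},\pi}}
\end{equation}
is exact. The scheme $\bar D^\nu$ consists of two copies of each $Y_{\{i,i'\}}$,
which $\tau$ exchanges. So \eqref{eqn:equalizer} is the stated description of
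$\sO_{X_\pi}$.

It remains to show that $X_\pi$ is slc. As in Lemma~\ref{lem:extension}, a
compatible family on a union of strata of $X_K$ extends, one stratum at a time, to
a section of $\mathcal{H}^0(\sC^\bullet)=\sO_X$. So the proof of
Proposition~\ref{prop:strata} shows that each $Y_I$ is a closed subscheme of $X$,
and that $Y_I\cap Y_J=Y_{I\cup J}$.

Let $x$ be a codimension one point of $X_\pi$. For dimension reasons it lies on at
most two of the $Y_i$. If it lies on only one, then $X_\pi$ is regular or nodal at
$x$ by \S\ref{sec:conventions}. If it lies on two, then by \S\ref{sec:conventions}
and \eqref{eqn:equalizer} the ring $\sO_{X_\pi,x}$ is the fiber product of two DVRs
over their common residue field. This is a node. Hence $X_\pi$ is demi-normal. By
adjunction, $K_{X_\pi}=K_X|_{X_\pi}$ is $\bQ$-Cartier and the normalization of
$X_\pi$, with its conductor, is lc \cite[4.8]{Kol13}.
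\end{proof}

\begin{remark}[What remains for properness]\label{rmk:limits}
Our results say that, in the range $en<p-1$ and for liftable semi-stable models,
the lc limit is a stable family as soon as it exists. Two further problems separate
this from the valuative criterion of properness.
\begin{itemize}
\item The lc limit has to be constructed. For the semi-stable MMP in relative
dimension two, see \cite{BMP,TY}. For results in relative dimension three, see
\cite{HW,XX}. Theorem~\ref{intro:mmp} supplies vanishing on each step of such an
MMP, but not the steps themselves.
\item Semi-stable reduction may require a highly ramified extension, and its
special fiber need not be liftable. The proof needs $v(a)<1$, so it gives no
information when $en\geq p-1$. We do not claim that this bound is optimal.
\end{itemize}
\end{remark}

\end{document}
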